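# Growth of quantized function fields and uniruledness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a noncommutative deformation of an affine variety of log general type, of any dimension $d$, grows strictly faster than $n^d$. Hence only uniruled varieties have function fields which can be quantized by algebras of the classical growth. This excludes the phase spaces of Beauville's systems on K3 surfaces. More generally, a deformation of growth $n^d$ of a prime PI algebra whose centre is of log general type is again PI. For a generically symplectic bracket, growth $n^d$ forces the log Kodaira dimension to be at most $0$.

## Introduction

In [ER], Enriquez and Rubtsov reduced the quantization of Beauville's lagrangian fibration to that of the function field of the underlying surface. For the canonical cone of a curve they obtained explicit commuting differential operators. For a K3 surface they had no explicit quantization.

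Formal quantizations of smooth affine Poisson varieties always exist [Ko]. The question is when there is one of algebraic nature. An algebra of differential operators, for example, has a filtration with the same growth as its classical limit.

Kontsevich [Ko] formalized this as *semi-formal* deformations, and constructed them for Poisson manifolds with suitable compactifications. He noted that K3 surfaces do not satisfy his conditions, and that abelian varieties have no such quantization. For surfaces, Artin's conjecture [Ar] suggests that a deformation which is not finite over its centre must start from a ruled surface. Ingalls [In] studied the corresponding infinitesimal problem for orders.

In this paper we prove this prediction in all dimensions, assuming only a bound on growth (Theorem 1.1). We sharpen it for symplectic brackets (Theorem 1.2). In Section 6 we deduce a characterization of uniruled varieties, and show that no algebra of minimal growth quantizes Beauville's K3 systems, even birationally.

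No noetherian or finite generation hypothesis is made. This matters for the birational statements, because the reduction of a finitely generated subalgebra of a quantized field is a graded linear series which need not be finitely generated. Such series can even involve infinitely many divisors [Ma], so there is no preferred compactification.

The proof has four steps.

- Section 1 shows, by counting multilinear polynomials, that this series is stable under polydifferential operators of very high order.
- Sections 2 and 3 turn their symbols into a space of vector fields of nonnegative degree. We use the orthogonality argument of [BDPP, BFJ], and degrees similar to the adelic degrees of [CM].
- Section 4 realizes this degree approximately on a single variety. It is an analogue, along a distribution, of the special Fujita approximations conjectured by C. Li and constructed in [Tr].
- Section 5 obtains a contradiction by Enoki's Monge–Ampère method (see [CP, Gu]).

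The base field is $\mathbb C$.

## 1. Deformations of minimal growth

### 1.1. The main results

A *deformation* of an algebra $B$ is a $\mathbb C[[\hbar]]$-algebra $\mathcal A$ without $\hbar$-torsion, such that $\bigcap_n\hbar^n\mathcal A=0$ and $\mathcal A/\hbar\mathcal A=B$. It need not be complete.

We say that $\mathcal A$ has *growth $n^d$* if $\mathcal A[\hbar^{-1}]$ is an increasing union of $\mathbb C((\hbar))$-subspaces $\mathcal A_n$, $n\ge0$, with
$$1\in\mathcal A_0,\qquad \mathcal A_a\mathcal A_b\subset\mathcal A_{a+b},\qquad \liminf_{n\to\infty} n^{-d}\dim\mathcal A_n<\infty .$$
We call $\mathcal A$ *PI* if $\mathcal A[\hbar^{-1}]$ satisfies a nonzero polynomial identity.

Let $U$ be an integral affine variety. Choose a smooth projective variety $X$, a simple normal crossing (snc) divisor $D$, and a proper birational morphism $X\setminus D\to U$. The log Kodaira dimension of $U$ is $\bar\kappa(U)=\kappa(K_X+D)$, and $U$ is of *log general type* if $\bar\kappa(U)=\dim U$. If $U'\to U$ is dominant and generically finite, then $\bar\kappa(U')\ge\bar\kappa(U)$ [Ii, Ch. 11].

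**Theorem 1.1.** *Let $B$ be a prime PI algebra whose centre contains $\mathbb C[U]$, where $U$ is of log general type and of dimension $d\geq1$. Then every deformation $\mathcal A$ of $B$ of growth $n^d$ is PI. If $B$ is commutative, so is $\mathcal A$.*

Suppose that $B$ is a commutative domain and that $\mathcal A$ is not commutative. Let $k$ be maximal with $[\mathcal A,\mathcal A]\subset\hbar^k\mathcal A$. Then $\hbar^{-k}[\ ,\ ]$ induces a nonzero Poisson bracket on $B$, and hence on $\operatorname{Frac}B$.

**Theorem 1.2.** *Let $B$ be a commutative domain containing $\mathbb C[U]$, with $\dim U=d\ge 1$. Assume that $B$ has a noncommutative deformation of growth $n^d$ whose bracket is nondegenerate on $\operatorname{Frac}B$. Then $\bar\kappa(U)\le0$.*

Quantum tori show that this bound is attained. The last assertion of Theorem 1.1 follows from the first by the next lemma.

**Lemma 1.1.** *A PI deformation $\mathcal A$ of a commutative domain $B$ is commutative.*

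*Proof.* The algebra $\mathcal A$ is a domain. If it is not commutative, some $\partial=\hbar^{-k}\operatorname{ad}a$ induces a nonzero derivation $\bar\partial$ of $B$. By Posner's theorem, the central localization of $\mathcal A$ is finite dimensional over its centre. So $\sum z_i\partial^i=0$ for some central elements $z_i\in\mathcal A$, not all in $\hbar\mathcal A$. Reduction gives a nontrivial linear relation over $B$ between the powers of $\bar\partial$. This is impossible, since $\bar\partial^{\,i}$ is a differential operator of order exactly $i$. $\square$

### 1.2. The associated linear series

Until the end of Section 4 we assume the following:

> $B$ is prime PI with centre $Z\supset\mathbb C[U]$, where $\dim U=d\geq1$, and $\mathcal A$ is a deformation of $B$ of growth $n^d$ which is not PI.

Set $K=\operatorname{Frac}Z$. By Posner's theorem, $BK$ is central simple over $K$, and $B\cap K=Z$.

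Let $B_n$ be the image of $\mathcal A_n\cap\mathcal A$ in $B$, and set $W_n=B_n\cap Z$. Lifts of linearly independent elements are linearly independent, so
$$1\in W_0,\qquad W_aW_b\subset W_{a+b},\qquad \textstyle\bigcup W_n=Z,\qquad\liminf n^{-d}\dim W_n<\infty. \tag{1}$$

After multiplying the indices by a constant, $W_1$ contains generators of $\mathbb C[U]$. Among them are algebraically independent elements $x_1,\dots,x_d$. If $Z$ has $e$ elements linearly independent over $\mathbb C(x_1,\dots,x_d)$, then the lower limit in (1) is at least $e/d!$. So $K$ is finite over $\mathbb C(x_1,\dots,x_d)$. Reindexing again, we assume that $W_1$ generates the field $K$.

### 1.3. Polydifferential operators of high order

For a $\mathbb C$-multilinear map $P$, set
$$(\operatorname{ad}_{j,z}P)(g_1,\dots,g_m)=P(g_1,\dots,zg_j,\dots,g_m)-zP(g_1,\dots,g_m).$$
A map $P:K^m\to K$ is polydifferential of *order* $\le\ell$ if it is killed by every product of $\ell+1$ such operations.

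**Proposition 1.1.** *There is an integer $C_0$ with the following property. For every $C$, there are $m\geq1$ and a nonzero polydifferential operator $P:K^m\to K$, of order $\ell>Cm$, such that*
$$P(W_{n_1},\dots,W_{n_m})\subset W_{n_1+\dots+n_m+C_0m}\quad\text{for all }n_1,\dots,n_m. \tag{2}$$
*If $B$ is commutative, $P$ can be chosen to commute with all derivations $\{f,\cdot\}$, $f\in B$.*

*Proof.* Consider the multilinear noncommutative polynomials in $m$ variables over $\mathbb C((\hbar))$. They form a space of dimension $m!$. Let $\mathcal Q$ be the $\mathbb C[[\hbar]]$-submodule of those $Q$ for which $Q(\mathcal A,\dots,\mathcal A)\subset\mathcal A$.

The module $\mathcal Q$ contains all monomials. It contains no $\mathbb C((\hbar))$-line, since $\mathcal A$ is separated and not PI. As $\mathbb C[[\hbar]]$ is complete, $\mathcal Q$ is therefore free of rank $m!$. Reduction modulo $\hbar$ embeds $\mathcal Q/\hbar\mathcal Q$ in the space of multilinear maps $B^m\to B$. We obtain an $m!$-dimensional space of maps $\bar Q$ satisfying
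$$\bar Q(B_{n_1},\dots,B_{n_m})\subset B_{n_1+\dots+n_m}.$$

Each $\bar Q$ is a differential operator over $Z$ in each argument. Indeed, fix the other arguments. Then $Q$ has the form $a\mapsto\sum u_iav_i$, with $u_i\in\hbar^{-k}\mathcal A$ and $v_i\in\mathcal A$, where $k$ depends only on $Q$. If $\tilde z$ lifts $z\in Z$, then $\operatorname{ad}_{j,\tilde z}$ replaces $u_i$ by $[u_i,\tilde z]$, which gains a factor $\hbar$. So $k+1$ such operations kill $\bar Q$.

Choose a $K$-basis $e_1,\dots,e_q\in B$ of $BK$. Every $K$-linear endomorphism of a central simple algebra has the form $b\mapsto\sum a_iba_i'$. Apply this to the coordinate functions and clear denominators. We get jointly injective $Z$-linear maps $\lambda_1,\dots,\lambda_q:B\to Z$, and an integer $a$, with $\lambda_j(B_n)\subset W_{n+a}$ and $e_i\in B_a$.

Call *components* of $\bar Q$ the $q^{m+1}$ maps
$$Z^m\to Z,\qquad(z_1,\dots,z_m)\mapsto\lambda_j\bar Q(z_1e_{i_1},\dots,z_me_{i_m}).$$
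Differential operators extend uniquely to localizations. So the components extend to polydifferential operators on $K$, and they determine $\bar Q$. They satisfy (2) with $C_0=2a$.

Suppose that for some integer $C$ and all $m$, every component has order $\le Cm$. Such an operator is determined by its values on the $m$-tuples of monomials in $x_1,\dots,x_d$ of total degree $\le Cm$. There are at most $2^{(C+d)m}$ such tuples. Hence
$$m!\le q^{m+1}\,2^{(C+d)m}\dim W_{(C+C_0)m}.$$
By (1), the last factor is $O(m^d)$ along an infinite sequence of integers $m$. This is a contradiction.

If $B$ is commutative, take $e_1=1$ and $\lambda_1=\mathrm{id}$, so that $P=\bar Q$. The last assertion holds because $Q$ commutes with all $\mathbb C[[\hbar]]$-linear derivations of $\mathcal A$. $\square$

## 2. Divisors and degrees

### 2.1. The curve class of the linear series

A *model* is a smooth projective variety with function field $K$. A *divisor* is a $\mathbb Q$-divisor on some model, identified with its pull-backs to higher models.

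The letter $\nu$ denotes a divisorial valuation $K^\times\twoheadrightarrow\mathbb Z$, with valuation ring $\mathcal O_\nu$. We write $\nu(G)$ for the coefficient of a divisor $G$ at $\nu$. Inequalities and maxima of divisors are taken at all $\nu$. We set $H^0(G)=\{f\in K:\nu(f)\ge-\nu(G)\text{ for all }\nu\}$.

A nonzero finite dimensional subspace $V\subset K$ defines a base point free divisor $L_V$ by
$$\nu(L_V)=\max_{0\neq f\in V}(-\nu(f)).$$
We have $L_{VV'}=L_V+L_{V'}$ and $L_{V+V'}=\max(L_V,L_{V'})$.

We use the following facts from [La, §§1.6, 2.2, 11.4], where $N,N'$ are nef.

- An intersection number of nef divisors does not decrease when a factor $N$ is replaced by $N'$ with $N'-N$ pseudo-effective.
- Khovanskii–Teissier inequality: $(N'\cdot N^{d-1})^d\ge (N')^d\,(N^d)^{d-1}$.
- Siu's inequality: $\operatorname{vol}(N-N')\ge N^d-d\,N'\cdot N^{d-1}$.
- Fujita's theorem: if $G$ is big, then $\operatorname{vol}G=\sup_k(k^{-1}L_{H^0(kG)})^d$.

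Set $H_n=L_{W_n}/n$. These divisors are effective, nef and big, and $H_n\le H_{n'}$ when $n\mid n'$. Limits in $n$ are taken along divisibility.

Since $W_n$ defines a birational map, $\dim W_n^k\sim H_n^d\,(kn)^d/d!$ as $k\to\infty$. So (1) gives
$$0<v:=\lim H_n^d<\infty .$$

If $N$ is nef, then $N\cdot H_n^{d-1}$ is increasing in $n$. It is bounded, since $CH_1-N$ is pseudo-effective for some $C$. Thus
$$\gamma(G)=\lim G\cdot H_n^{d-1}$$
exists for every divisor $G$. On each model, $\gamma$ is a movable curve class: it is linear, it depends only on the numerical class, and it is nonnegative on effective divisors. For $N$ nef we have
$$N\cdot H_n^{d-1}\le\gamma(N),\qquad H_n^d\le\gamma(H_n)\le v,\qquad v^{d-1}N^d\le\gamma(N)^d. \tag{3}$$

**Lemma 2.1.** *For each $M\ge1$ there are $c\in K^\times$ and an integer $C$ such that $c\,H^0(aH_M)\subset W_{\lfloor a\rfloor+C}$ for all rational $a\ge0$.*

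*Proof.* The algebra $\bigoplus_kH^0(kL_{W_M})t^k$ is the normalization of $\mathbb C[W_Mt]$. Take a nonzero homogeneous element $ct^{k_0}$ of the conductor. Then $c\,H^0(kL_{W_M})\subset W_{M(k+k_0)}$ for all $k\geq0$. Apply this with $k=\lceil a/M\rceil$. $\square$

### 2.2. Degrees of spaces of vector fields

A *log model* is a pair $x=(X,D)$, where $X$ is a model on which some $H_p$ is defined, and $D=\operatorname{supp}H_p$ is snc. Then $X\setminus D\to U$ is a generically finite dominant morphism, so
$$\kappa(K_X+D)\ge\bar\kappa(U). \tag{4}$$
We write $(Y,D_Y)\ge(X,D)$ if $Y$ dominates $X$ and $D_Y$ contains the preimage of $D$. The log models form a directed set, and every model is dominated by one of them.

Let $T=\operatorname{Der}_{\mathbb C}K$. The pull-back of $T_X(-\log D)$ to $\mathcal O_\nu$ is a lattice $\Lambda_{x,\nu}\subset T$. For $0\ne s\in T^{\otimes\ell}$, the orders of $s$ with respect to the lattices $\Lambda_{x,\nu}^{\otimes\ell}$ are the coefficients of a divisor $\operatorname{div}_xs$. Set
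$$\deg_xs=\gamma(\operatorname{div}_xs).$$
This number depends only on the line $Ks$.

For a $K$-subspace $F\subset T$ of dimension $r\geq1$, let $\deg_xF$ be the degree of the line $\wedge^rF\subset T^{\otimes r}$. Set $\deg_x0=0$.

**Lemma 2.2.**

1. *If $y\ge x$, then $\Lambda_{y,\nu}\subset\Lambda_{x,\nu}$ and $\deg_yF\le\deg_xF$.*
2. *The number $m_x=\sup_F\deg_xF\geq0$ is finite.*
3. *We have $\deg_x(F+F')+\deg_x(F\cap F')\ge\deg_xF+\deg_xF'$.*

*Proof.* Part 1 holds because logarithmic forms pull back to logarithmic forms. For part 2, embed $T_X(-\log D)$ in a sum of copies of some $\mathcal O(A)$. Then $\deg_xF\le r\gamma(A)$.

For part 3, intersect each subspace with $\Lambda_{x,\nu}$. The sum of the lattices of $F$ and $F'$ lies in the lattice of $F+F'$, and their intersection is the lattice of $F\cap F'$. Now take determinants. $\square$

## 3. Vector fields of nonnegative degree

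### 3.1. The degree of a symbol

Let $P:K^m\to K$ have order exactly $\ell$. For indices $j_1,\dots,j_\ell$, the identity
$$(\operatorname{ad}_{j_1,z_1}\cdots\operatorname{ad}_{j_\ell,z_\ell}P)(g_1,\dots,g_m)=s(dz_1,\dots,dz_\ell)\,g_1\cdots g_m \tag{5}$$
defines a tensor $s\in T^{\otimes\ell}$. For some choice of the indices, $s\ne0$. We call such an $s$ a *symbol* of $P$.

**Proposition 3.1.** *Given a log model $x$ and $\varepsilon>0$, there is $C$ with the following property. If $P$ satisfies (2) and has order $\ell>Cm$, then its symbols satisfy $\deg_xs\ge-\varepsilon\ell$.*

*Proof.* Let $x=(X,D)$, with $D=\operatorname{supp}H_p$. Cover $X$ by finitely many Zariski charts, each with functions $u_1,\dots,u_d\in K$ as follows. Each $u_i$ is either regular on the chart, or the inverse of an equation of a component of $D$. The forms $du_i$ in the first case, and $du_i/u_i$ in the second, make up a frame of $\Omega^1_X(\log D)$.

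We choose, in this order, a large integer $b$, a small rational number $\eta>0$, and a multiple $M$ of $p$ such that $H=H_M$ satisfies $H^d\ge v-\eta^2$. The implied constants in $O(\cdot)$ will not depend on $M$.

*Auxiliary linear systems.* For each chart, and each $\tau\in(b^{-1}\mathbb Z\cap[0,p])^d$, set
$$G_\tau=\max\big(0,\ -\operatorname{div}u_1-\tau_1H,\ \dots,\ -\operatorname{div}u_d-\tau_dH\big).$$
The divisor $N_\tau=G_\tau+pH$ is a positive multiple of some $L_V$, so it is nef. It is at most $pH$ plus the sum of the polar divisors of the $u_i$ on $X$. So $a=\gamma(N_\tau)-pv$ is bounded independently of $M$ and $\tau$.

Write $H-\eta G_\tau=(1+\eta p)H-\eta N_\tau$. Siu's inequality and (3) give
$$\operatorname{vol}(H-\eta G_\tau)\ge v-d\eta a-O(\eta^2),\qquad \gamma(H-\eta G_\tau)\le v-\eta a .$$
By Fujita's theorem, for $k$ divisible enough, the nef divisor $N'=k^{-1}L_{H^0(k(H-\eta G_\tau))}$ satisfies $(N')^d\ge v-d\eta a-O(\eta^2)$. By (3), $\gamma(N')\ge v-\eta a-O(\eta^2)$. Therefore
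$$\Gamma_\tau:=H-\eta G_\tau-N'\ge0,\qquad\gamma(\Gamma_\tau)=O(\eta^2).$$
Use the same $k$ for all charts and all $\tau$, and let $\Gamma$ be the sum of all the $\Gamma_\tau$. Then $\gamma(\Gamma)=O_b(\eta^2)$.

Now let $P$ and $s$ be given. Let $r_j$ be the number of indices $j_1,\dots,j_\ell$ equal to $j$. Choose positive multiples $n_j$ of $k$ with $r_j/\eta\le n_j\le r_j/\eta+k$. Set
$$n=\sum n_j\le\ell/\eta+km .$$

*The estimate at one valuation.* Fix $\nu$ and a chart containing its centre. Put $h=\nu(H)$ and $w_i=\max(0,-\nu(u_i))$. Then $w_i\le\nu(D)\le ph$, so there is $\tau$ with
$$w_i\le\tau_ih\le w_i+h/b\quad\text{for all } i.$$
For this $\tau$ we have $\nu(G_\tau)=0$. Choose $g_j\in H^0(n_j(H-\eta G_\tau))$ with $\nu(g_j)=-n_j(h-\nu(\Gamma_\tau))$.

Let $c$ be given by Lemma 2.1. Apply (5) to the arguments $cg_j$, with $z_t=u_{i_t}$. We get
$$c^mg_1\cdots g_m\,s(du_{i_1},\dots,du_{i_\ell})=\sum_{I\subset\{1,\dots,\ell\}}\pm\Big(\prod_{t\notin I}u_{i_t}\Big)P_I , \tag{6}$$
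where $P_I$ is the value of $P$ whose $j$th argument is $cg_j\prod_{t\in I,\,j_t=j}u_{i_t}$.

We have $u_i\in H^0(\tau_iH+G_\tau)$ and $r_j\le\eta n_j$. So this argument lies in
$$c\,H^0\Big(\big(n_j+\textstyle\sum_{t\in I,\,j_t=j}\tau_{i_t}\big)H\Big).$$
Put $\tau_I=\sum_{t\in I}\tau_{i_t}\le p\ell$. By Lemma 2.1 and (2), $P_I\in W_{n'}$ for a positive integer $n'\le n+\tau_I+C_1m$. Here $C_1$ depends only on $M$ and $C_0$.

Let $\Theta=H_{n''}$, where $n''$ is divisible by $M$ and by all positive integers up to $n+p\ell+C_1m$. This divisor does not depend on $\nu$. We have $\Theta\ge H$ and $\gamma(\Theta-H)\le\eta^2$. Moreover,
$$\nu(P_I)\ge-(n+\tau_I)h-\nu(R),\qquad\text{where } R=(n+p\ell)(\Theta-H)+C_1m\Theta .$$
Insert this in (6), and use $\tau_ih\le w_i+h/b$. We obtain
$$\nu\big(c^ms(du_{i_1},\dots,du_{i_\ell})\big)+\sum_tw_{i_t}\ \ge\ -n\,\nu(\Gamma)-\frac\ell bh-\nu(R).$$

*Conclusion.* The minimum of the left side over $(i_1,\dots,i_\ell)$ is the coefficient of $\operatorname{div}_x(c^ms)$ at $\nu$. Since $\nu$ was arbitrary,
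$$\operatorname{div}_x(c^ms)\ge-n\Gamma-\frac\ell bH-R .$$
Applying $\gamma$ gives
$$-\frac{\deg_xs}{\ell}\le\frac vb+O_b(\eta)+C_2\frac m\ell ,$$
where $C_2$ does not depend on $P$. Each term is at most $\varepsilon/3$ if $b$ is large, then $\eta$ is small, and finally $\ell/m$ is large. $\square$

### 3.2. One subspace for all log models

**Proposition 3.2.** *There is a nonzero subspace $F\subset T$ with $\deg_xF\ge0$ for every log model $x$.*

*Proof.* Fix $x$ and $\varepsilon>0$. Propositions 1.1 and 3.1 give $s\in T^{\otimes\ell}$ with $\deg_xs\ge-\varepsilon\ell/d$. Take a model over $X$ on which $s$ spans a line subbundle of $\mathcal E^{\otimes\ell}$, where $\mathcal E$ is the pull-back of $T_X(-\log D)$.

Reflexive tensor products of sheaves which are semistable for a movable class are semistable [GKP, §4]. So the maximal $\gamma$-slope of $\mathcal E^{\otimes\ell}$ is $\ell$ times that of $\mathcal E$. Hence $\mathcal E$ has a nonzero subsheaf of slope $\ge-\varepsilon/d$. Its generic fibre is a nonzero subspace of $T$ with $\deg_x\ge-\varepsilon$.

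Consequently, for each pair $\lambda=(x,\varepsilon)$ there is a subspace $F_\lambda\neq0$ with
$$\deg_xF_\lambda\ge m_x-\varepsilon .$$
Indeed, we have just proved this when $m_x=0$, and it is clear when $m_x>0$.

Order the pairs $\lambda$ by increasing $x$ and decreasing $\varepsilon$. The numbers $m_x$ decrease to a limit $m_\infty\ge0$. The nonzero spaces $\sum_{\lambda'\ge\lambda}F_{\lambda'}$ decrease with $\lambda$, so they are all equal to one space $F$ for $\lambda$ large.

For such $\lambda=(x,\varepsilon)$, the space $F$ is a sum of at most $d$ spaces $F_{\lambda'}$, each with $\deg_xF_{\lambda'}\ge m_\infty-\varepsilon$. By Lemma 2.2(3), the function $m_x-\deg_x$ is subadditive under sums of subspaces. Thus
$$\deg_xF\ge m_x-d(m_x-m_\infty+\varepsilon).$$
The right side tends to $m_\infty\geq0$, and the left side is nonincreasing in $x$. $\square$

## 4. Passing to a single model

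The number $\deg_xF$ includes contributions from divisors lying over the singular locus of the distribution $F$ on $X$. So it can exceed the degree of the corresponding subsheaf of $T_X(-\log D)$. We now remove this discrepancy by changing the polarization slightly.

Fix a log model $(X_0,D_0)$ with $D_0=\operatorname{supp}H_1$. Let $F$ be given by Proposition 3.2, and set $r=\dim F$.

**Proposition 4.1.** *For every $\varepsilon>0$ there exist:*

- *a model $Y\to X_0$ on which the reduced preimage $D'$ of $D_0$ is snc;*
- *a nef divisor $N$ on $Y$ with $N\ge H_1$ and $\gamma(N)\le2v$;*
- *an invertible subsheaf $\mathcal M\subset\wedge^rT_Y(-\log D')$ with $\mathcal M\cdot N^{d-1}\ge-\varepsilon$.*

The proof occupies the rest of this section. We differentiate $W_M$ repeatedly along $F$, and compare upper and lower bounds for the volumes obtained.

### 4.1. Differentiating a linear system

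Fix $\delta>0$. The numbers $\deg_yF$ are nonnegative and nonincreasing in $y$. So there is a log model $x$ with $\deg_xF-\deg_yF\le\delta$ for all $y\ge x$. Put $F_\nu=F\cap\Lambda_{x,\nu}$.

For $y\ge x$, let $\Delta_y=\operatorname{div}_xe-\operatorname{div}_ye$, where $e$ spans $\wedge^rF$. Its coefficient at $\nu$ is the length of $F_\nu/(F\cap\Lambda_{y,\nu})$. So $\Delta_y$ is integral, effective and increasing in $y$. With $\mathfrak m_\nu$ the maximal ideal of $\mathcal O_\nu$, we have
$$\gamma(\Delta_y)\le\delta,\qquad\mathfrak m_\nu^{\nu(\Delta_y)}F_\nu\subset\Lambda_{y,\nu}. \tag{7}$$

On some model $X_1$, the lattices $F_\nu$ come from a vector bundle $\mathcal F$. Then $\gamma(\det\mathcal F)=\deg_xF\ge0$. Choose an effective very ample divisor $A$ on $X_1$ such that $\mathcal F(A)$ is globally generated. Set
$$S=H^0(A)\subset K,\qquad\Xi=H^0(X_1,\mathcal F(A))\subset F .$$
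For a finite dimensional subspace $V\subset K$ and an integer $i\ge0$, define
$$\partial_iV=S^2V+\operatorname{span}\{\,t\,\xi(f)-2i\,f\,\xi(t):\ f\in V,\ t\in S,\ \xi\in\Xi\,\}.$$
Clearly $L_{\partial_iV}\ge L_V+2A$.

Given $\nu$, choose $t_0\in S$ with $\nu(t_0)=-\nu(A)$. Write $f=t_0^{2i}f'$, $t=t_0t'$ and $\xi=t_0\xi'$. The functions $t'$ are regular at the centre of $\nu$ on $X_1$, and the derivations $\xi'$ generate $F_\nu$. The Leibniz rule gives
$$t\,\xi(f)-2i\,f\,\xi(t)=t_0^{2i+2}\big(t'\xi'(f')-2i\,f'\xi'(t')\big). \tag{8}$$
Taking $t=t_0$, we see in particular that
$$t_0^{2i+2}\,\xi'(f')\in\partial_iV. \tag{9}$$

Next choose a small rational number $\eta>0$. Then choose $M$ such that $J=\eta M$ is an integer and $H=H_M$ satisfies
$$H^d\ge v-\eta^2,\qquad A\cdot H^{d-1}\ge\gamma(A)-\eta . \tag{10}$$
For a positive multiple $k$ of $M$, say that $V$ has *type $(k,i)$* if there are $y_1,\dots,y_i\ge x$ with
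$$L_V\le kH+2iA+2(\Delta_{y_1}+\dots+\Delta_{y_i}).$$

**Lemma 4.1.** *If $V$ has type $(k,i)$, then $V^n$ has type $(nk,ni)$, and $\partial_iV$ has type $(k,i+1)$.*

*Proof.* The first statement is clear. For the second, choose $y=(Y,D_Y)\ge x,y_1,\dots,y_i$, with $Y$ dominating $X_1$. We require that $H$ and all $\Delta_{y_j}$ be defined on $Y$, and that $\operatorname{supp}H\subset D_Y$.

Fix $\nu$ and set $e=\nu(\Delta_y)$. At the centre of $\nu$ on $Y$, let $z_0$ be an equation of $kH$, and $z_j$ an equation of $\Delta_{y_j}$. For $f\in V$ we have
$$f'=u\,z_0^{-1}\prod_{j\geq1} z_j^{-2},$$
with $u$ regular at the centre.

By (7), the functions $\xi'(u)$, $\xi'(t')$ and $\xi'(z_j)$ have valuation $\ge-e$. So does $\xi'(z_0)/z_0$, because the divisor of $z_0$ lies in $D_Y$. For $j\geq1$ we have $\nu(z_j)\le e$, hence $\nu(\xi'(z_j)/z_j)\ge-2e$. Formula (8) now gives the required bound, with $y_{i+1}=y$. $\square$

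### 4.2. Comparison of volumes

For $V$ of type $(k,i)$, set
$$N_V=L_V/k,\qquad\Phi(V)=N_V^d-H^d-2d\,\frac ik\,A\cdot H^{d-1}.$$
By (7), $\gamma(N_V)\le v+2(i/k)(\gamma(A)+\delta)$. Suppose that $i/k\le2\eta$. Then (3) and (10) give $\Phi(V)\le4d\eta\delta+O(\eta^2)$, with a constant independent of $M$ and $V$. So for $\eta$ small,
$$\Phi(V)\le5d\eta\delta. \tag{11}$$

On the other hand, let $N,N'$ be nef, with $N\ge H$ and $N'=N+2aA+G$, where $a\ge0$ and $G\ge0$. Expanding $(N')^d-N^d=(N'-N)\cdot\sum_j(N')^jN^{d-1-j}$ gives
$$(N')^d-N^d\ge2da\,A\cdot H^{d-1}+G\cdot N^{d-1}. \tag{12}$$

Start from $V_0=W_M$, which has type $(M,0)$. Set $V_{i+1}=\partial_iV_i$, and write $L_{V_{i+1}}=L_{V_i}+2A+G_i$. Then $\Phi(V_0)=0$, and (12) gives
$$\Phi(V_{i+1})-\Phi(V_i)\ge M^{-1}G_i\cdot N_{V_i}^{d-1}\ge0 .$$
Sum over $i<J$ and use (11). We find an index $j<J$ such that, with $N=N_{V_j}$,
$$G_j\cdot N^{d-1}\le5d\delta. \tag{13}$$

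For $n\ge1$, apply $\partial_{nj},\partial_{nj+1},\dots,\partial_{nj+nJ-1}$ successively to $V_j^n$. The result $V'_n$ has type $(nM,nj+nJ)$. Write
$$L_{V_n'}=nL_{V_j}+2nJA+G'_n .$$
Since $\Phi(V_j^n)=\Phi(V_j)\ge0$, inequalities (11) and (12) give
$$\frac1{nJ}\,G'_n\cdot N^{d-1}\le5d\delta. \tag{14}$$

### 4.3. Bounding the poles

Let $Y$ be a model dominating $X_0$ and $X_1$, on which $N$ is defined and $D'$ is snc. For a prime divisor $E\subset Y$, let $p(E)\ge0$ be the order of the pole along $E$ of the rational map $\mathcal F\dashrightarrow T_Y(-\log D')$.

**Lemma 4.2.** *If $E\cdot N^{d-1}>0$ and $\nu=\operatorname{ord}_E$, then*
$$p(E)\le\nu(G_j)+\liminf_{n\to\infty}\frac{\nu(G'_n)}{nJ}.$$

*Proof.* Put $g=\nu(G_j)$ and $\tilde V=t_0^{-2j}V_j$. Then $\tilde V\supset W_M$. Let $f_0\in\tilde V$ have the least valuation, and denote this valuation by $-\beta$. Then $\beta\ge0$, and $\beta>0$ if $E\subset D'$.

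The map defined by $V_j$ is generically finite on $E$. So there are $f_1,\dots,f_{d-1}\in\tilde V$ such that the functions $y_a=f_a/f_0$ restrict to a transcendence basis of $\mathbb C(E)$. Together with a uniformizer $z$, they are étale coordinates at the generic point of $E$.

Consider one of the generators $\xi'$ of $F_\nu$, and write
$$\xi'=\sum_a\xi'(y_a)\,\partial_{y_a}+\frac{\xi'(z)}z\,z\partial_z .$$
By (9), $\nu(\xi'(f_a))\ge-\beta-g$ for $0\le a\le d-1$. Hence $\nu(\xi'(y_a))\ge-g$.

Put $q=-\nu(\xi'(z)/z)$. As a section of $T_Y(-\log D')$, the field $\xi'$ has a pole of order at most $\max(g,q)$ if $E\subset D'$, and at most $\max(g,q-1)$ otherwise. So this order is at most $g$, unless $q>g$ and either $\beta>0$ or $q\ge2$. Assume that we are in this remaining case. It suffices to show that $\nu(G_n')\ge nJq-O(1)$.

Since $q>g$, the expression for $\xi'$ shows that
$$\nu(\xi'(\phi))=\nu(\phi)-q\quad\text{whenever }\phi\in K^\times,\ \nu(\phi)\ne0. \tag{15}$$

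If $\beta>0$, take $\phi=f_0^n\in\tilde V^n$. If $\beta=0$, then $q\geq2$. Since $\tilde V$ contains $1$ and generates $K$, some $\phi\in\tilde V^{n_0}$ has valuation not divisible by $q$. This $\phi$ lies in $\tilde V^n$ for all $n\ge n_0$.

In both cases $\nu(\phi)=-n\beta+O(1)$, and (15) applies to all iterated derivatives of $\phi$. So
$$\nu\big((\xi')^{nJ}\phi\big)=-n\beta-nJq+O(1).$$
By (9), $t_0^{2n(j+J)}(\xi')^{nJ}\phi$ belongs to $V_n'$. This gives $\nu(G_n')\ge nJq-O(1)$. $\square$

*Proof of Proposition 4.1.* The sheaf $\mathcal M=\det\mathcal F\otimes\mathcal O_Y(-r\sum p(E)E)$ embeds in $\wedge^rT_Y(-\log D')$.

For a divisor $G$ on any higher model, the projection formula gives $G\cdot N^{d-1}=\sum_{E\subset Y}\operatorname{ord}_E(G)\,E\cdot N^{d-1}$. So Lemma 4.2, (13) and (14) imply
$$\mathcal M\cdot N^{d-1}\ge\det\mathcal F\cdot N^{d-1}-10rd\delta .$$
We also have $N\ge H\ge H_1$, $N^d\ge v-\eta^2$ and $\gamma(N)\le v+O(\eta)$.

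Write $\det\mathcal F=A_1-A_2$, with $A_1,A_2$ ample on $X_1$. In (10) we may take $M$ so divisible that $A_1\cdot H^{d-1}\ge\gamma(A_1)-\eta$. Then also $A_1\cdot N^{d-1}\ge\gamma(A_1)-\eta$. By (3), for $\lambda>0$,
$$N^d+d\lambda\,A_2\cdot N^{d-1}\le(N+\lambda A_2)^d\le v^{1-d}\big(\gamma(N)+\lambda\gamma(A_2)\big)^d .$$
Taking $\lambda=\sqrt\eta$ gives $A_2\cdot N^{d-1}\le\gamma(A_2)+O(\sqrt\eta)$. Since $\gamma(\det\mathcal F)\ge0$, we conclude that
$$\mathcal M\cdot N^{d-1}\ge-10rd\delta-O(\sqrt\eta).$$
Choose first $\delta$, and then $\eta$, small enough. $\square$

## 5. Proofs of the main theorems

### 5.1. Tensor fields on pairs of log general type

**Proposition 5.1.** *Let $X$ be smooth projective of dimension $d$, let $D$ be snc with $K_X+D$ big, and let $A$ be an ample line bundle. There is $c>0$ with the following property. Let $Y\to X$ be birational, with $Y$ smooth projective and the reduced preimage $D'$ of $D$ snc. Then for every nef and big divisor $N$ on $Y$, and every invertible subsheaf $\mathcal M\subset T_Y(-\log D')^{\otimes r}$,*
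$$\mathcal M\cdot N^{d-1}\le-c\,r\,\frac{N^d}{N\cdot A^{d-1}} .$$

We use Yau's theorem for compact Kähler orbifolds (see [Fa]). Given a Kähler form $\omega_0$ and a smooth positive volume form of mass $\int\omega_0^d$, there is a Kähler form $\omega_0+dd^c\varphi$ with this volume form. By the usual Moser iteration, the oscillation of $\varphi$ is bounded in terms of $\omega_0$ and an upper bound for the density.

*Proof.* By continuity we may assume that $N$ is ample. Choose $e\ge2$ such that $K_X+(1-1/e)D$ is big. Then choose a multiple $q$ of $e$, and a nonzero section $\sigma$ of $q(K_X+(1-1/e)D)-A$.

Fix a metric on $A$ whose Chern form $\alpha$ is Kähler. Then $dV=|\sigma|^{2/q}$ is a finite measure on $X$. Write $dV=\rho\,\alpha^d$. These choices do not depend on $Y$.

Let $\mathcal Y$ be the orbifold with underlying space $Y$ and isotropy of order $e$ along each component of $D'$. Its charts are given by $z=w^e$ in the boundary coordinates. Since $z\partial_z=e^{-1}w\partial_w$, the inclusion of $\mathcal M$ gives a nonzero holomorphic section $s$ of $T_{\mathcal Y}^{\otimes r}\otimes\mathcal M^{-1}$.

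The section $\sigma$ is a twisted logarithmic pluricanonical form vanishing to order at least $q/e$ along $D$. Its pull-back has the same property along $D'$. So it is a holomorphic section of $qK_{\mathcal Y}-A$.

Fix an orbifold Kähler form $\omega_0$ in the class $N$, and a smooth volume form $\Omega$ on $\mathcal Y$. These data give a metric on $qK_{\mathcal Y}-A$, with Chern form $\theta$, such that $dV=\|\sigma\|^{2/q}\Omega$. Rescaling $\Omega$, we may assume $\|\sigma\|^2\le1/2$. For $0<\epsilon\le1/2$, put
$$\psi=\log(\|\sigma\|^2+\epsilon),\qquad\chi=\frac\epsilon{\|\sigma\|^2+\epsilon}.$$
Then $dd^c\psi\ge-(1-\chi)\theta$.

Let $\omega=\omega_0+dd^c\varphi$ solve
$$\omega^d=c_\epsilon\,e^{\psi/q}\,\Omega,\qquad\inf\varphi=0 ,$$
where $c_\epsilon$ is the normalizing constant. We have $c_\epsilon\to N^d/\int dV$ as $\epsilon\to0$. Below, $C$ denotes constants independent of $\epsilon$. The densities are bounded above, so $0\le\varphi\le C$. Moreover,
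$$-q\operatorname{Ric}\omega=\alpha+\theta+dd^c\psi\ \ge\ \alpha-C\chi\,\omega_0 . \tag{16}$$

*The Bochner inequality.* Let $\mathcal R$ be the normalized curvature of $T_{\mathcal Y}^{\otimes r}\otimes\mathcal M^{-1}$. For $t>0$,
$$dd^c\log(|s|^2+t)\ge-\frac{\langle\mathcal Rs,s\rangle}{|s|^2+t}.$$
Integrate against $\omega^{d-1}$ and let $t\to0$. For a Kähler metric, the mean curvature of the tangent bundle is the Ricci endomorphism. Thus
$$\mathcal M\cdot N^{d-1}\le\frac rd\int\lambda_{\max}(\operatorname{Ric}\omega)\,\omega^d ,$$
where $\lambda_{\max}$ is the largest eigenvalue with respect to $\omega$.

On a dense open set, the smallest eigenvalue of $\alpha$ with respect to $\omega$ is at least $1/\operatorname{tr}_\alpha\omega$. Also $\omega^d\ge c_\epsilon\,dV$. So (16) gives
$$\mathcal M\cdot N^{d-1}\le-\frac{r\,c_\epsilon}{dq}\int\frac{dV}{\operatorname{tr}_\alpha\omega}+C\int\chi\,\omega_0\wedge\omega^{d-1}. \tag{17}$$

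*The first integral.* We have $\int(\operatorname{tr}_\alpha\omega)\,\alpha^d=d\,N\cdot A^{d-1}$. By the Cauchy–Schwarz inequality,
$$\int\frac{dV}{\operatorname{tr}_\alpha\omega}\ge\frac{\big(\int_X\rho^{1/2}\alpha^d\big)^2}{d\,N\cdot A^{d-1}} .$$

*The second integral.* Set $\Pi=\sum_{i=0}^{d-2}\omega_0^{i+1}\wedge\omega^{d-2-i}$. Integration by parts gives
$$\int(-\psi)\,\omega_0\wedge\omega^{d-1}=\int(-\psi)\,\omega_0^d+\int\varphi\,(-dd^c\psi)\wedge\Pi\le C,$$
because $0\le\varphi\le C$ and $-dd^c\psi\le C\omega_0$.

On the set $\{\|\sigma\|^2\le\sqrt\epsilon\}$ we have $-\psi\ge-\log(2\sqrt\epsilon)$. Since $-\psi\geq0$ everywhere, the mass of this set for $\omega_0\wedge\omega^{d-1}$ tends to $0$. Outside it, $\chi\le\sqrt\epsilon$. So the second integral in (17) tends to $0$.

The proposition follows, with
$$c=\frac{\big(\int_X\rho^{1/2}\alpha^d\big)^2}{q\,d^2\int_XdV}.\qquad\square$$

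### 5.2. Proof of Theorem 1.1

Suppose that $\mathcal A$ is not PI. By (4), $K_{X_0}+D_0$ is big. Fix an ample line bundle $A_0$ on $X_0$, and $C$ such that $CH_1-A_0$ is pseudo-effective.

The divisors $N$ of Proposition 4.1 satisfy
$$N^d\ge H_1^d,\qquad N\cdot A_0^{d-1}\le C^{d-1}N\cdot H_1^{d-1}\le C^{d-1}\gamma(N)\le2vC^{d-1}.$$
So Proposition 5.1 bounds $\mathcal M\cdot N^{d-1}$ from above by a negative constant which does not depend on $\varepsilon$. For $\varepsilon$ small, this contradicts Proposition 4.1. Hence $\mathcal A$ is PI, and Lemma 1.1 gives the last assertion. $\square$

### 5.3. Proof of Theorem 1.2

By Lemma 1.1 the deformation is not PI, so Sections 1–3 apply. Let $P$ be given by Proposition 1.1, commuting with all $\xi_f=\{f,\cdot\}$, $f\in B$. Let $s$ be a symbol of $P$. By (5),
$$\xi_f\big(s(dz_1,\dots,dz_\ell)\big)=\sum_ts(dz_1,\dots,d(\xi_fz_t),\dots,dz_\ell).$$
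Compare this with the same identity for $\xi_{f^2}=2f\xi_f$. We get
$$\sum_t\{f,z_t\}\,s(dz_1,\dots,dz_{t-1},df,dz_{t+1},\dots,dz_\ell)=0 .$$
By polarization in $f$, the endomorphisms $dz\mapsto\{f,z\}\,df$ span the symplectic Lie algebra over $K$. So $s$ is fixed by the symplectic group, which acts irreducibly on $T\otimes\bar K$.

By Kempf's theorem [Ke], the stabilizer of a nonzero $SL_d$-unstable vector lies in a proper parabolic subgroup. Therefore some $SL_d$-invariant polynomial $I$, with rational coefficients and homogeneous of degree $e>0$, does not vanish at $s$.

We view $I(s)$ as an element of $(\wedge^dT)^{\otimes e\ell/d}$. For a log model $x=(X,D)$, we have $\operatorname{div}_xI(s)\ge e\operatorname{div}_xs$. Hence
$$\frac{\deg_xs}\ell\le-\frac1d\,\gamma(K_X+D).$$
Since $\ell/m$ can be arbitrarily large, Proposition 3.1 gives $\gamma(K_X+D)\le0$.

Suppose that $\bar\kappa(U)\ge1$. By (4), some space $V=H^0(k(K_X+D))$ has dimension at least $2$. Then
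$$k\,\gamma(K_X+D)\ge\gamma(L_V)\ge L_V\cdot H_1^{d-1}>0,$$
which is a contradiction. $\square$

## 6. Quantization of function fields

### 6.1. Algebraic quantizations and uniruled varieties

Let $K$ be a function field of transcendence degree $d$. By an *algebraic quantization* of $K$ we mean a noncommutative deformation, of growth $n^d$, of some domain with fraction field $K$. Every noncommutative semi-formal deformation of an affine model, in the sense of [Ko], is of this kind.

**Corollary 6.1.** *Let $X$ be a variety of dimension $d\ge2$. If $\mathbb C(X)$ has an algebraic quantization, then $X$ is uniruled. Moreover, $X$ is uniruled if and only if some finite extension of $\mathbb C(X)$ has an algebraic quantization.*

*Proof.* If $X$ is not uniruled, the canonical class of each smooth projective model is pseudo-effective [BDPP]. The boundary of an affine model supports a big divisor. So every affine model is of log general type. Every domain with fraction field $\mathbb C(X)$ contains the coordinate ring of such a model, and Theorem 1.1 applies. It applies to finite extensions too, since they are not uniruled either.

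Conversely, if $X$ is uniruled, some finite extension of $\mathbb C(X)$ has the form $K'(t)$, with $K'\ne\mathbb C$. Choose a finitely generated algebra $R$ with fraction field $K'$, and a nonzero derivation $\partial$ of $R$. The Ore extension $(R\otimes\mathbb C[[\hbar]])[t;\hbar\partial]$ is a noncommutative deformation of $R[t]$. Give degree $1$ to the generators of $R$, and a sufficiently large degree to $t$. This filtration has growth $n^d$. $\square$

The result can also be stated inside the skew fields used in [ER].

**Corollary 6.2.** *Let $K$ be the function field of a non-uniruled variety of dimension $d$, and let $K_\hbar$ be any noncommutative deformation of $K$. Let $a_1,\dots,a_p\in K_\hbar$ be any elements whose reductions generate the field $K$. Let $V$ be the span of $1,a_1,\dots,a_p$ over $\mathbb C((\hbar))$. Then*
$$\lim_{n\to\infty}n^{-d}\dim V^n=\infty .$$

*Proof.* The algebra $K_\hbar\cap\bigcup_nV^n$ is a deformation of a domain with fraction field $K$. It is not commutative, because the bracket of $K_\hbar$ is a nonzero biderivation and so cannot vanish on a set of generators. By the proof of Corollary 6.1, it does not have growth $n^d$. $\square$

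### 6.2. The case of Beauville's systems

Let $S$ be a projective K3 surface. The phase space $S^{[g]}$ of Beauville's fibration has trivial canonical class, and so does $S^g$. Corollary 6.1 therefore gives the following.

**Corollary 6.3.** *For every $g\geq1$, neither $\mathbb C(S^{[g]})$ nor any of its finite extensions has an algebraic quantization. The same holds for the function field of any projective hyperkähler manifold or abelian variety.*

The commuting Hamiltonians of [ER] exist in the formal skew fields attached to any quantization of an affine model of $S$. For the canonical cone of a curve, the function field of the phase space also has an algebraic quantization, by differential operators. By Corollary 6.3 there is no counterpart for a K3 surface, for any choice of affine model, of quantization, or of generators.

*Remark.* We have shown that $n^{-d}\dim V^n$ tends to infinity. We do not claim that the Gelfand–Kirillov dimension exceeds $d$, and the rate of growth remains to be determined.
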